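\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\mot}{\mathrm{mot}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[The generalized Hodge conjecture for Stein manifolds]
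{On the generalized Hodge conjecture for Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the coniveau filtration on the cohomology, with integer or finite coefficients, of every Stein manifold of finite type. It depends only on the homotopy type and can be read off from complex cobordism. In dimension $n$, every integral class of degree $k$ is supported on an analytic subset of codimension at least $\lfloor (k-\log_2 n)/2\rfloor$, and a logarithmic loss is unavoidable.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a complex manifold and let $\Lambda$ be $\Z$ or $\Z/m$. A class $\alpha\in H^k(S;\Lambda)$ has \emph{coniveau at least $c$} if it vanishes on the complement of a closed analytic subset of codimension at least $c$. Such classes form a subgroup $N^cH^k(S;\Lambda)$, which is zero if $k<2c$. The group $N^cH^{2c}(S;\Z)$ consists of the classes of analytic cycles. The \emph{generalized Hodge conjecture}, in Grothendieck's formulation \cite{Gr}, predicts the analogous filtration with rational coefficients on a projective manifold. On a Stein manifold there is no Hodge structure to obstruct coniveau, but torsion obstructions have been known since the work of Atiyah and Hirzebruch \cite{AH}. The problem is to find all obstructions, in all degrees and codimensions.

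We solve it for Stein manifolds of \emph{finite type}, meaning those with a strongly plurisubharmonic exhaustion function whose critical set is compact. Affine algebraic manifolds and strongly pseudoconvex domains in Stein manifolds are of this kind.

The answer involves the complex cobordism spectrum $\MU$. Write $\pi_*\MU=\Z[a_1,a_2,\ldots]$ with $\deg a_i=2i$. The Eilenberg--MacLane spectrum $H\Z$ is obtained from $\MU$ by killing the $a_i$, and $H\Z/m$ by killing $a_0=m$ as well. Thus $H\Lambda$ is an $\MU$-module with one free cell for each finite set $I$ of killed generators. Let $H\Lambda_s$ be the union of the cells with $|I|\le s$. For a space $X$ of the homotopy type of a finite complex, put
\[
 F_sH^k(X;\Lambda)=\operatorname{im}\bigl(H\Lambda_s^k(X)\to H^k(X;\Lambda)\bigr),
\]
with $F_s=0$ for $s<0$. This is the filtration given by the universal coefficient spectral sequence of Adams \cite{Ad} and Conner and Smith \cite{CS}, which passes from $\operatorname{Tor}^{\MU^*}(\MU^*(X),\Lambda)$ to $H^*(X;\Lambda)$. Its first step $F_0$ is the image of $\MU^*(X)$. Our main result is the following.

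\begin{theorem}\label{th:main}
Let $S$ be a Stein manifold of finite type, and let $\Lambda=\Z$ or $\Z/m$. For all integers $k,c\ge0$ we have
\[
 N^cH^k(S;\Lambda)=F_{k-2c}H^k(S;\Lambda).
\]
\end{theorem}

The right hand side can be estimated by homotopy theory. Set
\[
 \nu(s)=2^{s+3}-s-5,
\]
so that $\nu$ takes the values $3,10,25,56,\ldots$ for $s=0,1,2,3,\ldots$.

\begin{theorem}\label{th:sharp}
Let $k\ge 2c\ge 4$. The equality $N^cH^k(S;\Z)=H^k(S;\Z)$ holds for all $n$-dimensional Stein manifolds $S$ of finite type if and only if
\[
 n<k+\nu(k-2c).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $S$ be a Stein manifold of finite type and dimension $n\ge1$.
\begin{itemize}
\item[(a)] Pullback by any continuous map from $S$ to a Stein manifold of finite type preserves the coniveau filtration.
\item[(b)] Every class in $H^k(S;\Z)$ has coniveau at least $\lfloor(k-\log_2n)/2\rfloor$.
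\item[(c)] Every class in $H^k(S;\Z)$ has a nonzero multiple of coniveau $\lfloor k/2\rfloor$. If $H^*(S;\Z)$ is torsion free, the class itself has this coniveau.
\item[(d)] A class in $H^k(S;\Z/m)$ vanishes off a nowhere dense closed analytic subset if and only if it lies in $F_{k-2}$.
\end{itemize}
\end{corollary}

Let us compare these statements with the literature. Most earlier work concerns the case $k=2c$. Even dimensional rational classes on Stein manifolds are analytic by the Oka--Grauert principle; see Cornalba and Griffiths \cite{CG}, and Buchstaber \cite{Bu} for the denominators. Forstneri\v c, Smrekar and Sukhov \cite{FSS} represented the top dimensional integral classes of $q$-complete manifolds by analytic cycles when their degree is even. Totaro \cite{To} showed that cycle classes lift to complex cobordism. Topological obstructions in other degrees appear in the work of Benoist and Ottem \cite{BO} on strong coniveau.

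The closest result is a recent theorem of Benoist \cite[Theorem 1.5]{B2}: on a finite dimensional Stein space, every integral class of degree $k\ge2$ has coniveau at least one. His theorem needs neither smoothness nor finite type. Under these two assumptions, Theorem \ref{th:main} determines all the further steps of the filtration, and it also covers finite coefficients.

The inclusion $N^c\subset F_{k-2c}$ follows from Benoist's comparison theorem for Stein compacta \cite{B1} and deep known results in motivic homotopy theory. The main work lies in the converse, and it has two parts.

First we find an algebraic support for the class $\alpha\times[\mathrm{pt}]$ near a totally real model $K\times(S^2)^r$ of $S\times(\CP^1)^r$, with $r$ large. To do so we compute the algebraic cobordism of \'etale neighbourhoods of such models (Theorem \ref{th:cob}). We use the simplicial construction of semi-topological cohomology theories due to Friedlander and Walker \cite{FW}. A relation between motivic weights and Adams-type filtrations is familiar from work of Levine \cite{Le} and Pstr\k{a}gowski \cite{Ps}.

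Next we lift the boundary of this small support to infinity in a manifold of the form $S\times(\CP^1)^r\times\C^L$, and project to $S$. The technique of carrying a homology class through the sublevel sets of a $q$-convex exhaustion by lifting boundaries comes from \cite{FSS}, where it rests on theorems of Dor \cite{Do} and of Drinovec Drnov\v sek and Forstneri\v c \cite{DF}. Those theorems require a smooth source. Our supports may be singular along their boundary, so we prove a lifting theorem for singular sources (Theorem \ref{th:lift}).

For an arbitrary Stein manifold, Theorem \ref{th:main} applies to every regular sublevel set of a strongly plurisubharmonic exhaustion. We do not treat the passage to the limit.

\begin{problem}
Is the coniveau filtration a homotopy invariant of Stein manifolds of infinite type?
\end{problem}

\section{Topological preliminaries}\label{sec:top}

We work in the $\infty$-categories of spaces and spectra. The module $H\Lambda$ is the tensor product over $\MU$ of the two-cell modules $\MU/a_i$. It carries the product filtration, and
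\begin{equation}\label{eq:layers}
 H\Lambda_j/H\Lambda_{j-1}=\bigoplus_{|I|=j}\Sigma^{j+2d(I)}\MU,\qquad d(I)=\sum_{i\in I}i .
\end{equation}
The homotopy groups of these layers form the Koszul resolution of $\Lambda$. By its exactness, each of the maps
\[
 H\Lambda\to H\Lambda/H\Lambda_0\to H\Lambda/H\Lambda_1\to\cdots
\]
is zero on homotopy groups. Induction on the layers now shows the following.

\smallskip
$(*)$ \emph{If an $\MU$-module $M$ has a filtration with $s+1$ free layers, then every module map $M\to H\Lambda$ factors through $H\Lambda_s$.}
\smallskip

The same holds after localization at a prime. In particular, $F_s$ does not depend on the choice of the $a_i$.

\begin{lemma}\label{lem:F}
Let $X$ be a finite complex, $s\ge0$ and $\alpha\in H^k(X;\Z)$.
\begin{itemize}
\item[(a)] If the reduction of $\alpha$ lies in $F_sH^k(X;\Z/m)$ for every $m$, then $\alpha\in F_s$.
\item[(b)] If $\dim X<k+\nu(s)$, then $\alpha\in F_s$.
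\item[(c)] Any product of $s+1$ Milnor operations $Q_i$ annihilates $F_sH^k(X;\Z/2)$ and the mod $2$ reduction of $F_sH^k(X;\Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $C=H\Z/H\Z_s$. The group $C^k(X)$ is finitely generated, and $\alpha\in F_s$ if and only if its image $\bar\alpha\in C^k(X)$ vanishes.

(a) The map $(H\Z/m)_s\to H\Z/m$ factors through $(H\Z_s)/m$. Hence $\bar\alpha$ vanishes in $(C/m)^k(X)$. So it is divisible by every $m$, and is zero.

(b) Fix a prime $p$. The splitting $\BP\to\MU_{(p)}$ is a map of $E_2$-rings \cite{CM}. Filter the $\BP$-module $H\Z_{(p)}$ by the Koszul complex on the generators $v_i$, of degree $2p^i-2$, and let $B_s$ be the $s$-th stage. The lowest cell of $H\Z_{(p)}/B_s$ has dimension
\[
 \sum_{i=1}^{s+1}(2p^i-1)\ \ge\ \sum_{i=1}^{s+1}(2^{i+1}-1)=\nu(s).
\]
Thus $\alpha$ lifts $p$-locally to $B_s^k(X)$. The map $B_s\to H\Z_{(p)}$ factors through $\MU_{(p)}\otimes_{\BP}B_s$, which has $s+1$ free layers. By $(*)$, the class $\bar\alpha$ vanishes at $p$. This holds for every $p$.

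(c) The mod $2$ cohomology of each layer \eqref{eq:layers} lies in degrees of a single parity, and $Q_i$ has odd degree. So if a class on $H\Lambda_s$ vanishes on $H\Lambda_{j-1}$, its image under $Q_i$ vanishes on $H\Lambda_j$. Apply this $s+1$ times.
\end{proof}

We next state the results from motivic homotopy theory over $\C$ that we use. Let $T=\A^1/(\A^1\setminus0)$. For a motivic spectrum $E$ put $E\{w\}=\Sigma^{2w,w}E$. For a smooth variety $V$, let $E(V)$ be the spectrum of maps $\Sigma^\infty V_+\to E$. Complex realization $E\mapsto E_\C$ is monoidal, preserves colimits, and sends $\MGL$ to $\MU$. It gives natural maps $E(V)\to E_\C(V(\C))$.

\begin{itemize}
\item[(M1)] The motivic Eilenberg--MacLane spectrum $H\Z^{\mot}$ is $\MGL/(a_1,a_2,\ldots)$, and $\MGL^{p,q}(V)=0$ for $p>2q$ (Hopkins, Morel and Hoyois \cite{Ho}). Hence $H\Lambda^{\mot}$ has a filtration $H\Lambda^{\mot}_s$ which realizes to $H\Lambda_s$, with layers $\bigoplus_{|I|=j}\Sigma^j\MGL\{d(I)\}$.
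\item[(M2)] $\MGL$ is a filtered colimit of finite extensions of spheres $\mathbf 1\{d\}$. This comes from the Schubert cells; see \cite{We}.
\item[(M3)] The smooth affine quadric $W_l$ of dimension $2l$ is equivalent to $T^{\wedge l}$ \cite{ADF}. For smooth affine $V$, the space of motivic maps $V\to W_l$ is the simplicial set $\Sing^{\A^1}W_l(V)$ of algebraic singular simplices \cite{AHW}.
\item[(M4)] The group $\pi_iH\Lambda^{\mot}\{w\}(V)$ is the higher Chow group $CH^w(V,i;\Lambda)$ \cite{V1}. Its elements are represented by cycles of codimension $w$ in $V\times\A^i$. It vanishes for $i<0$.
\item[(M5)] If a class in $H^k_{\text{\'et}}(V;\Z/m)$ vanishes off an algebraic subset $Z$ of codimension at least $c$, it lifts to the motivic cohomology group $H^{k,k-c}(V;\Z/m)$.
\end{itemize}

For (M5), recall that the cone of the map from the motivic complex $\Z/m(w)$ to its \'etale version has Zariski cohomology sheaves $\mathcal H^q$ with $q>w$ only, by the Rost--Voevodsky theorem \cite{V2}. The Gersten resolution \cite{BlO} gives $H^p_Z(V,\mathcal H^q)=0$ for $p<c$. So the cone has no cohomology with supports in $Z$ in degrees $\le w+c$. Take $w=k-c$.

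\section{Analytic and geometric preliminaries}\label{sec:an}

Let $K$ be a semianalytic Stein compact in a complex manifold, and let $\cO(K)$ be the ring of germs of holomorphic functions along $K$. We need two facts.

\begin{itemize}
\item[(A1)] The ring $\cO(K)$ is noetherian (Frisch \cite{Fr}). It is regular, since its completions at maximal ideals are power series rings. Hence it is a filtered colimit of smooth $\C$-algebras (Popescu \cite{Po}).
\item[(A2)] Suppose that $K$ lies in a Stein manifold $S$, and let $W$ be an $\cO(S)$-scheme of finite presentation. Then $H^k_{\text{\'et}}(W_{\cO(K)};\Z/m)$ is the colimit of the singular cohomology groups $H^k((W_{\cO(U)})^{\mathrm{an}};\Z/m)$ over the Stein neighbourhoods $U$ of $K$ (Benoist \cite[Theorem 6.1]{B1}).
\end{itemize}

Our main analytic tool is the following.

\begin{theorem}\label{th:lift}
Let $P$ be a compact complex manifold and $F\subset\C^N$ a closed complex submanifold of dimension $e\ge2$. Let $\varphi\ge0$ be a smooth exhaustion function on $P\times F$. Assume that each $\varphi(u,\cdot)$ is strongly plurisubharmonic and has no critical points where it is positive.

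Let $Z\subset\C^M$ be a closed analytic subset of dimension less than $e$. Denote by $A$, $A^\circ$ and $\Sigma$ its intersections with the closed unit ball, the open unit ball and the unit sphere. Let $f_0$ be a holomorphic map from a neighbourhood of $A$ in $Z$ to $P\times F$, with $\varphi\circ f_0>0$ on $\Sigma$.

Then for every $\epsilon>0$ there is a homotopy of holomorphic maps $f_t\colon A^\circ\to P\times F$, $t\in[0,1]$, such that $\varphi\circ f_t>\varphi\circ f_0-\epsilon$ and $f_1$ is proper.
\end{theorem}

For $0<\delta<1$ choose a maximal $\delta$-separated subset $\Sigma_\delta\subset\Sigma$. For $a\in\Sigma_\delta$ set
\[
 g_a(x)=\exp\bigl(\delta^{-2}(\langle x,a\rangle-1)\bigr).
\]
On the closed unit ball we have $|g_a(x)|\le\exp(-|x-a|^2/2\delta^2)$, with equality on the sphere. Counting separated points in $\R^{2M}$ gives, on this ball,
\begin{equation}\label{eq:tail}
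 \sum_a|g_a(x)|\le C,\qquad \sum_{|a-x|>R\delta}|g_a(x)|\le Ce^{-R^2/4}.
\end{equation}
Here and below, $C$ denotes constants independent of $\delta$.

The next lemma adapts Donaldson's idea \cite{Dn} of avoiding zeros by perturbing the coefficients of peak functions. We choose the coefficients at random.

\begin{lemma}\label{lem:peak}
There is $\eta>0$ with the following property. For every $\delta\in(0,1)$ and all complex subspaces $H_a\subset\C^N$ of dimension $e-1$, there are $\xi_a\in H_a$ with $|\xi_a|\le1$ and $|\sum_a\xi_ag_a|\ge\eta$ on $\Sigma$.
\end{lemma}

\begin{proof}
The compact semianalytic set $\Sigma$ has real dimension at most $2e-3$. The number of components of its intersection with a ball and an affine subspace is uniformly bounded. Vitushkin's entropy estimate \cite[Chapters 3 and 5]{YC} therefore shows that, for $0<\theta<1$, the set $\Sigma\cap B(a,\delta)$ is covered by $C\theta^{-(2e-3)}$ balls of radius $\theta\delta$ centred in it.

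Choose the $\xi_a$ independently and uniformly in the unit balls of the $H_a$. Put $R=\theta^{-1/(4M)}$ and
\[
 h_a=\sum_{0<|b-a|\le R\delta}\xi_b\,g_b/g_a .
\]
We have $|g_b/g_a|=\exp((|x-a|^2-|x-b|^2)/2\delta^2)$, and the gradient of $g_b/g_a$ has norm $\delta^{-2}|b-a|\,|g_b/g_a|$. Hence $h_a$ is $C/\delta$-Lipschitz on $B(a,\delta)$.

Let $E_a$ be the event that $|\xi_a+h_a|\le\theta$ somewhere on $\Sigma\cap B(a,\delta)$. Once the other coefficients are fixed, $E_a$ confines $\xi_a$ to $C\theta^{-(2e-3)}$ balls of radius $C\theta$. Since $H_a$ has real dimension $2e-2$, the probability of $E_a$ is at most $C\theta$.

Moreover, $E_a$ is independent of the family of events $E_b$ with $|b-a|>2R\delta$. There are at most $CR^{2M}=C\theta^{-1/2}$ remaining events. For small $\theta$, independently of $\delta$, the Lov\'asz local lemma \cite{EL} gives a choice for which no $E_a$ occurs. The balls $B(a,\delta)$ cover $\Sigma$, so \eqref{eq:tail} gives
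\[
 \Bigl|\sum_b\xi_bg_b\Bigr|\ge e^{-1/2}\theta-Ce^{-(R-1)^2/4}\quad\text{on }\Sigma .
\]
The right hand side exceeds $\theta/2$ for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lift}]
Let $\pi$ be a holomorphic retraction of a neighbourhood of $F$ onto $F$. Fix $\mu,b>0$, and let $f=(u,y)$ be holomorphic near $A$ with $\varphi\circ f>\mu$ on $\Sigma$. We first raise $f$ by an amount depending only on $\mu$ and $b$.

For $x\in A$ consider the Taylor expansion
\[
 \varphi\bigl(u(x),\pi(y(x)+\zeta)\bigr)=\varphi(f(x))+2\re\ell_x(\zeta)+\re q_x(\zeta,\zeta)+L_x(\zeta)+O(|\zeta|^3).
\]
Here $\ell_x$ is complex linear, $q_x$ is complex bilinear and $L_x$ is Hermitian. Where $\varphi(f(x))\le b+2$, the coefficients and the remainder have bounds depending only on $b$, and $L_x(\zeta)\ge\kappa|\zeta|^2$ on $T_{y(x)}F$ with $\kappa=\kappa(b)>0$.

For $a\in\Sigma$ put $H_a=T_{y(a)}F\cap\ker\ell_a$. Let $n_a$ be the shortest vector in $T_{y(a)}F$ with $\ell_a(n_a)=1$. It is continuous in $a$, and bounded in terms of $\mu$ and $b$ where $\varphi(f(a))\le b+2$. Choose a continuous function $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,b+1]$ and to $0$ on $[b+2,\infty)$. Write $\chi_x=\chi(\varphi(f(x)))$. With $\xi_a$ as in Lemma \ref{lem:peak}, define
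\[
 v=\sum_a\chi_a\xi_ag_a,\qquad v'=-\frac12\sum_a\chi_a\,q_a(\xi_a,v)\,g_an_a .
\]
These maps are holomorphic. They satisfy $|v|\le C$ and $|v'|\le C|v|$ on $A$, with $C$ depending on $\mu,b$ but not on $f$.

By \eqref{eq:tail}, if $\omega$ is continuous on $A\times\Sigma$ and $\omega(a,a)=0$, then $\sum_a|\omega(x,a)g_a(x)|\to0$ uniformly on $A$ as $\delta\to0$. Consequently, uniformly on $A$,
\begin{gather*}
 \ell_x(v)=o(1),\qquad 2\ell_x(v')+q_x(v,v)=o(1),\\
 \operatorname{dist}(v,T_{y(x)}F)=o(1),\qquad v=\chi_x\sum_a\xi_ag_a+o(1).
\end{gather*}
Put $f^t=(u,\pi(y+tv+t^2v'))$. Where $\varphi\circ f\le b+2$, the Taylor expansion gives
\[
 \varphi\circ f^t\ge\varphi\circ f+\kappa t^2|v|^2-Ct^3|v|^2-o(1).
\]
Elsewhere $v$ and $v'$ are $o(1)$. Hence there is $t_0=t_0(\mu,b)>0$ such that, for small $\delta$, the maps $f^t$ with $0\le t\le t_0$ are defined near $A$ and satisfy
\[
 \varphi\circ f^t\ge\varphi\circ f+\tfrac12\kappa t^2|v|^2-o(1)\quad\text{on }A .
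\]
Thus $\varphi$ drops by an arbitrarily small amount. At the points of $\Sigma$ where $\varphi\circ f\le b+1$, it rises at time $t_0$ by at least $\gamma=\kappa t_0^2\eta^2/4$. Also $f^t\to f$ uniformly on compact subsets of $A^\circ$ as $\delta\to0$.

Fix $\mu$ with $\varphi\circ f_0>2\mu$ on $\Sigma$. Repeating this step more than $(b+1)/\gamma$ times, with total drop less than $\min(1,\mu)$, we achieve $\varphi\circ f>b$ on $\Sigma$.

Do this successively for $b=1,2,\ldots$. Choose the drops to have sum less than $\min(1,\mu,\epsilon)$. Keep the $b$-th homotopy within $2^{-b}$ of its initial map on $A\cap\{|x|\le1-1/b\}$. The concatenated homotopy converges locally uniformly on $A^\circ$. For every $b$, its limit $f_1$ satisfies $\varphi\circ f_1>b-1$ outside a compact subset of $A^\circ$. Hence $f_1$ is proper.
\end{proof}

We now apply the theorem to cohomology classes. Let $S\subset\C^d$ be a closed Stein submanifold of dimension $n$ and of finite type. Let $\rho$ be a strongly plurisubharmonic exhaustion whose critical points lie in $\{\rho<0\}$, and put $S_0=\{\rho\le0\}$. Choose a compact polyhedron $K\subset\C^d=\R^{2d}$ which contains $S_0$ and lies in a tubular neighbourhood of $S$. A class $\alpha\in H^k(S;\Lambda)$ induces a class $\alpha_K$ on $K$ by the tubular retraction.

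Let $Q=\{x_1^2+x_2^2+x_3^2=1\}\subset\C^3$, with real part $S^2$. Let $t$ generate $H^2(S^2;\Z)$, and set
\[
 K_r=K\times(S^2)^r\subset Y_r=\C^{2d}\times Q^r .
\]
The class $\alpha_K\times t^r$ has a unique germ of extension to neighbourhoods of $K_r$.

\begin{proposition}\label{prop:global}
Let $c\ge1$. Suppose that $\alpha_K\times t^r$ vanishes on $\Omega\setminus Z$, where $\Omega$ is a neighbourhood of $K_r$ in $Y_r$ and $Z\subset Y_r$ is algebraic of codimension at least $c+r$. Then $\alpha\in N^cH^k(S;\Lambda)$.
\end{proposition}

\begin{proof}
Put $P=(\CP^1)^r$, and let $\psi\colon P\to(S^2)^r\subset\R^{3r}$ be the standard diffeomorphism. Set $L=d+3r$ and $\cX=P\times S\times\C^d\times\C^{3r}$. Choose a smooth convex function $\lambda$ on $\R$ which vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. Define
\[
 \varphi(u,z,\zeta,\zeta')=|\zeta-\bar z|^2+|\zeta'-\psi(u)|^2+\lambda(\rho(z)).
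\]
This function satisfies the hypotheses of Theorem \ref{th:lift} with $F=S\times\C^L$ and $e=n+L$. Its zero set $\Gamma\cong P\times S_0$ is a deformation retract of $\cX$. Since $\psi$ is an immersion into $\R^{3r}$, the function $\varphi$ is strongly plurisubharmonic near $\Gamma$. So $D=\{\varphi<\epsilon\}$ is Stein for small $\epsilon$, and it also retracts to $\Gamma$.

Write $\zeta'=(\zeta'_1,\ldots,\zeta'_r)$ with $\zeta_j'\in\C^3$. For small $\epsilon$ and small $\tau\in\C^{2d}$, the formula
\[
 h_\tau=\Bigl(\Bigl(\frac{z+\zeta}2,\frac{z-\zeta}{2i}\Bigr)+\tau,\ \Bigl(\frac{\zeta'_j}{\sqrt{\zeta'_j\cdot\zeta'_j}}\Bigr)_{j=1}^r\Bigr)
\]
defines a holomorphic map $D\to\Omega$. On $\Gamma$ we have $h_0=(z,\psi(u))$. The map $(x,\tau)\mapsto h_\tau(x)$ is a submersion. Hence, for generic $\tau$, the set $Z'=h_\tau^{-1}(Z)$ has dimension at most $n+L-c<e$.

Let $\beta\in H^{k+2r}(\cX;\Lambda)$ be the product of $\alpha$ and the point class of $P$. It vanishes on $D\setminus Z'$. Thus $\beta|_D$ is Poincar\'e dual to the image of a Borel--Moore homology class $\sigma$ of $Z'$.

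Embed $D$ properly in some $\C^M$ so that $\{\varphi\le\epsilon/2\}$ lies in the open unit ball. Apply Theorem \ref{th:lift} to $Z'$ and its inclusion $f_0$ in $\cX$, with tolerance $\epsilon/4$. The set $B=Z'\cap\{\varphi\le\epsilon/4\}$ is compact in $A^\circ$, and the resulting homotopy consists of maps of pairs
\[
 f_t\colon(A^\circ,A^\circ\setminus B)\to(\cX,\cX\setminus\Gamma).
\]
Therefore the proper pushforward $(f_1)_*(\sigma|_{A^\circ})$ and the dual of $\beta$ have the same image in $H_*(\cX,\cX\setminus\Gamma)$. By Alexander duality, the corresponding cohomology classes agree on $\Gamma$, and hence on $\cX$. So $\beta$ vanishes off $f_1(A^\circ)$. By Remmert's theorem this is a closed analytic set of dimension at most $n+L-c$.

Its intersection with $P\times S\times\{\zeta_0\}$ has dimension at most $n-c$ for generic $\zeta_0\in\C^L$. The projection $Z''\subset S$ of this intersection is analytic of dimension at most $n-c$, since $P$ is compact. The product of $\alpha$ with the point class vanishes on $P\times(S\setminus Z'')$. Thus $\alpha$ vanishes on $S\setminus Z''$.
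\end{proof}

\section{Cobordism of \'etale neighbourhoods}\label{sec:cob}

In this section $K$ is any compact semialgebraic set of real points of a smooth affine variety $Y$ defined over $\R$. We regard $Y$ as a complex variety. An \emph{\'etale neighbourhood} of $K$ is an affine \'etale map $V\to Y$ together with a continuous section over $K$. These form a cofiltered system $K^h$, functorial in $(Y,K)$. For a presheaf $G$ on smooth varieties put $G(K^h)=\colim_VG(V)$.

In particular, a morphism $K^h\to W$ to an affine variety is a germ along $K$ of a complex Nash map. Let $\Delta^j$ be the standard simplex in real affine $j$-space. Then $G((K\times\Delta^\bullet)^h)$ is a simplicial object, and we denote its geometric realization by vertical bars.

\begin{lemma}\label{lem:nash}
Let $W$ be a smooth affine variety.
\begin{itemize}
\item[(a)] Morphisms $K^h\to W$ are dense among continuous maps $K\to W(\C)$. The maps
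\[
 |W((K\times\Delta^\bullet)^h)|\to|\Sing^{\A^1}W((K\times\Delta^\bullet)^h)|\to\Map(K,W(\C))
\]
are weak equivalences.
\item[(b)] If $W=W_l$ with $l\ge1$, then $\Sing^{\A^1}W(K^h)\to\Map(K,W(\C))$ is bijective on $\pi_0$ and surjective on $\pi_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Embed $W$ in $\A^N$ and choose an algebraic complement to its tangent bundle. Addition maps this complement to $\A^N$, and is \'etale along the zero section. So the resulting tubular retraction turns a morphism $K^h\to\A^N$ with values near $W$ into a morphism $K^h\to W$. Density now follows from the Weierstrass theorem.

Suppose that $G\colon K\times\Delta^j\to W(\C)$ is continuous and is given on the faces by compatible Nash germs. The simplicial ring $\A^1((K\times\Delta^\bullet)^h)$ is a contractible Kan complex, because a barycentric coordinate joins $0$ to $1$. Hence the boundary germs extend to a morphism $p\colon(K\times\Delta^j)^h\to\A^N$. The function $G-p$ vanishes on $K\times\partial\Delta^j$. It is therefore a uniform limit of polynomial maps divisible by the product of the barycentric coordinates. Adding such a map to $p$ and retracting gives a Nash map with the prescribed faces, homotopic to $G$ relative to them.

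It follows that $W((K\times\Delta^\bullet)^h)$ is a Kan complex and that the composite in (a) is a weak equivalence. The coordinate on $\Delta^1$ also shows that the functor $G\mapsto|G((K\times\Delta^\bullet)^h)|$ takes $\A^1$-homotopies of presheaves to homotopies. So the first map in (a) is a weak equivalence too.

(b) The group $SO_{2l+1}$ acts transitively on $W$, and its Lie algebra is spanned by nilpotent elements. Composing their flows gives a morphism $\sigma\colon W\times\A^N\to W$ with $\sigma(x,0)=x$, submersive in the second variable at $0$. On a subbundle complementary to the kernel of this derivative, the map $(x,v)\mapsto(x,\sigma(x,v))$ is \'etale along the zero section.

Thus two sufficiently close morphisms $f_0,f_1\colon K^h\to W$ satisfy $f_1=\sigma(f_0,v)$ for a small Nash map $v$. They are joined by the $\A^1$-homotopy $\sigma(f_0,\tau v)$, which is short for $\tau\in[0,1]$. Subdividing and using (a), we can replace any path in $\Map(K,W(\C))$ with Nash endpoints by a homotopic chain of such homotopies.
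\end{proof}

Put $K_r=K\times(S^2)^r\subset Y_r=Y\times Q^r$. By (M3) there is an equivalence $Q\simeq T$. It gives a class $t\in\mathbf 1^{2,1}(Q)$ whose realization generates $H^2(S^2;\Z)$. For a motivic spectrum $E$ define
\[
 E\langle K\rangle=\colim_rE\{r\}(K_r^h),\qquad E_\C\langle K\rangle=\colim_r(\Sigma^{2r}E_\C)(K_r).
\]
The transition maps are exterior multiplication by $t$. Both constructions are exact in $E$ and preserve sums and filtered colimits. Since $E_\C\langle K\times\Delta^\bullet\rangle$ is constant, realization gives a map
\begin{equation}\label{eq:compare}
 |E\langle K\times\Delta^\bullet\rangle|\to E_\C\langle K\rangle .
\end{equation}

\begin{theorem}\label{th:cob}
For $E=\MGL\{w\}$ and any $w\in\Z$, the map \eqref{eq:compare} identifies its source with the connective cover of its target.
\end{theorem}

\begin{proof}
Let $D(E,K)$ be the fibre of $E\langle K\rangle\to E_\C\langle K\rangle$. Call $E$ \emph{good} if, for every $K$,
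\[
 \pi_0D(E,K)=0\qquad\text{and}\qquad|\tau_{\ge1}D(E,K\times\Delta^\bullet)|\simeq0 .
\]

\emph{Step 1: the spheres $E=\mathbf 1\{w\}$ are good.}
For large $r$, let $A_r(K)$ be the space of unstable motivic maps $K_r^h\to T^{\wedge(w+r)}$. Multiplication by $t$ gives maps $A_r(K)\to A_{r+1}(K)$. We claim that stabilization is a weak equivalence
\[
 \colim_rA_r(K)\to\Omega^\infty E\langle K\rangle .
\]
Let $J$ be a finite complex and $V$ an \'etale neighbourhood of $K_r$. A stable map $(J\times V)_+\to\mathbf 1\{w+r\}$ is represented, for some $l$, by an unstable map
\[
 (J\times V)_+\wedge T^{\wedge l}\to T^{\wedge(w+r+l)}.
\]
Its pullback to $J\times V\times Q^l$ represents the product of the given stable map with $t^l$. Likewise, two unstable maps which agree stably become homotopic after multiplication by a power of $t$. So the map in question is bijective on homotopy classes of maps from every $J$. Since its target is an infinite loop space, the claim follows. The same argument applies to the realizations.

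By (M3) we have $A_r(K)\simeq\Sing^{\A^1}W_{w+r}(K_r^h)$. Lemma \ref{lem:nash}(b) shows that $E\langle K\rangle\to E_\C\langle K\rangle$ is bijective on $\pi_0$ and surjective on $\pi_1$. Hence $\pi_0D(E,K)=0$, and the induced map of connective covers has fibre $\tau_{\ge1}D(E,K)$. The functor $\Omega^\infty$ commutes with geometric realizations of connective spectra. By Lemma \ref{lem:nash}(a), the map of connective covers therefore becomes an equivalence after realization over $K\times\Delta^\bullet$. Thus $E$ is good.

\emph{Step 2: $\MGL\{w\}$ is good.}
Let $E'\to E\to E''$ be a cofibre sequence with $E'$ and $E''$ good. The long exact sequence gives $\pi_0D(E,K)=0$. Since $\pi_0D(E',K)=0$, the three spectra $\tau_{\ge1}D$ also form a cofibre sequence. So $E$ is good. Filtered colimits of good spectra are good, and (M2) completes this step.

\emph{Step 3: for $E=\MGL\{w\}$, the map $\pi_0E\langle K\rangle\to\pi_0E_\C\langle K\rangle$ is onto.}
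Take $x\in\MU^{2l}(K_r)$ with $l=w+r$. After increasing $r$ and multiplying by a power of $t$, we may represent $x$ by a map from $K_r$ to the Thom space of the tautological bundle of rank $l$ over a Grassmannian. Replace the Grassmannian by the affine variety of idempotent matrices of rank $l$.

On the compact preimage $K'\subset K_r$ of the unit disc bundle, approximate this map by a holomorphic map to the total space, transverse to the zero section. This is possible by the Weierstrass theorem, a holomorphic retraction and Sard's theorem. The zero set of the approximation misses the frontier of $K'$ in $K_r$. It therefore defines a closed complex submanifold $Z$ of codimension $l$ in a neighbourhood of $K_r$, whose cobordism class restricts to $x$.

The ideal of $Z$ in $\cO(K_r)$ is finitely generated. Near every point of $Z\cap K_r$ it is generated, Zariski locally, by $l$ of its generators. By compactness, finitely many relations express this. By (A1), the generators and these relations come from a smooth affine variety $V$. We obtain a holomorphic map $g$ from a neighbourhood of $K_r$ to $V$, and a subscheme $Z_V\subset V$ with preimage $Z$. Near each point of $g(Z\cap K_r)$, the scheme $Z_V$ is defined by $l$ equations whose pullbacks have independent differentials. Thus $Z_V$ is smooth of codimension $l$ at these points, and $g$ is transverse to it.

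Remove from $V$ the closed subset of $Z_V$ where it is not smooth of codimension $l$. The Gysin class of $Z_V$ in $\MGL^{2l,l}(V)$ then pulls back topologically to $x$. By Jouanolou's trick we can replace $V$ by an affine variety which is an affine space bundle over it, and lift $g|_{K_r}$ continuously. By Lemma \ref{lem:nash}(a), this lift is homotopic to a morphism $K_r^h\to V$. The pullback of the Gysin class by that morphism is the required preimage of $x$.

\emph{Conclusion.}
For $E=\MGL\{w\}$, the spectrum $E\langle K\rangle$ is connective by (M1). By Steps 2 and 3, the fibre of $E\langle K\rangle\to\tau_{\ge0}E_\C\langle K\rangle$ is $\tau_{\ge1}D(E,K)$. This holds for each $K\times\Delta^j$, and the realization of these fibres vanishes by Step 2.
\end{proof}

\begin{proposition}\label{prop:thin}
Let $k\ge2c\ge0$ and $\alpha\in F_{k-2c}H^k(K;\Lambda)$. There are an integer $r$, a neighbourhood $\Omega$ of $K_r$ in $Y_r(\C)$, and an algebraic subset $Z\subset Y_r$ of codimension at least $c+r$, such that $\alpha\times t^r$ vanishes on $\Omega\setminus Z$.
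\end{proposition}

\begin{proof}
Put $s=k-2c$ and $w=k-c$, so that $k=2w-s$. Consider \eqref{eq:compare} for $E=H\Lambda_s^{\mot}\{w\}$. By Theorem \ref{th:cob}, its cofibre on the $j$-th layer of $E$ has homotopy groups only in degrees less than $j$. So its cofibre on $E$ has homotopy groups only in degrees less than $s$, and \eqref{eq:compare} is onto on $\pi_s$.

By hypothesis, $\alpha$ lifts to $H\Lambda_s^k(K)=\pi_sE_\C(K)$. Hence, for some $r$, the class $\alpha\times t^r$ is the realization of an element of $\pi_s|G_\bullet|$, where
\[
 G_j=H\Lambda^{\mot}\{w+r\}\bigl((K_r\times\Delta^j)^h\bigr).
\]

Let $Z$ run through the algebraic subsets of $Y_r$ of codimension at least $c+r$. Let $V$ run through the \'etale neighbourhoods of $K_r\times\Delta^j$, and $O$ through its open neighbourhoods in $Y_r(\C)\times\C^j$. Denote the projections to $Y_r$ by $p$, and set
\[
 G'_j=\colim_{Z,V}H\Lambda^{\mot}\{w+r\}(V\setminus p^{-1}Z),\qquad
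 G''_j=\colim_{Z,O}(\Sigma^{2w+2r}H\Lambda)(O\setminus p^{-1}Z).
\]
The section of $V$ extends to a unique germ of a section over some $O$. We thus get simplicial maps $G_\bullet\to G'_\bullet\to G''_\bullet$. The products of neighbourhoods of $K_r$ with convex neighbourhoods of $\Delta^j$ are cofinal among the sets $O$, so $G''_\bullet$ is constant. By naturality, the composite sends our element to the restriction of $\alpha\times t^r$ in
\[
 \pi_sG''_0=\colim_{Z,\Omega}H^{k+2r}(\Omega\setminus Z;\Lambda).
\]
It remains to show that $\pi_s|G'_\bullet|=0$.

By (M4), $G_j'$ is connective. An element of $\pi_iG'_j$ is represented by a cycle of codimension $w+r$ in $(V\setminus p^{-1}Z)\times\A^i$. As $V$ is \'etale over $Y_r\times\A^j$, the Zariski closure of its projection to $Y_r$ has codimension at least $w+r-i-j$. If $i+j\le s$, this is at least $c+r$, and adding the closure to $Z$ kills the element. Therefore $\pi_iG'_j=0$ for $i+j\le s$. The skeletal filtration gives $\pi_s|G'_\bullet|=0$.
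\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:sharp}}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $S$ is connected, and that $k\ge2c$, since otherwise both sides vanish. Put $s=k-2c$ and $w=k-c$. Embed $S$ properly in $\C^d$, and choose $S_0$ as in Section \ref{sec:an}. It is a deformation retract of $S$.

Suppose first that $\alpha\in F_sH^k(S;\Lambda)$. There is nothing to prove if $c=0$. Otherwise choose the polyhedron $K$ as before Proposition \ref{prop:global}. By naturality, $\alpha_K\in F_s$. Propositions \ref{prop:thin} and \ref{prop:global} now give $\alpha\in N^c$.

Conversely, let $\alpha$ vanish off a closed analytic set $Z$ of codimension at least $c$. By Lemma \ref{lem:F}(a) we may assume that $\Lambda=\Z/m$. Write $Z$ as the common zero set of $f_1,\ldots,f_l\in\cO(S)$. Let $B$ be the intersection of $S$ with a closed ball containing $S_0$.

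Apply (A2) to $\Spec\cO(S)$ and to the complement in it of the zero scheme of the $f_i$. We find that the germ of $\alpha$ along $B$ comes from an \'etale class on $\Spec\cO(B)$ which vanishes off the zero scheme of the $f_i$. By (A1) and the compatibility of \'etale cohomology with filtered limits of schemes, these data descend to a smooth affine variety $V$. So we have a holomorphic map $g$ from a neighbourhood of $B$ to $V$, an algebraic set $Z_V\subset V$ with $g^{-1}(Z_V)=Z$ near $B$, and a class $\beta\in H^k_{\text{\'et}}(V;\Z/m)$. This class vanishes off $Z_V$ and satisfies $g^*\beta=\alpha$ near $B$.

Since $V$ is smooth, the preimage of an irreducible subvariety of codimension less than $c$ has codimension less than $c$ at each of its points. Hence the components of $Z_V$ of codimension less than $c$ miss $g(B)$. We remove them from $V$. By (M5), the class $\beta$ then lifts to a map
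\[
 \Sigma^\infty V_+\to\Sigma^{k,w}H\Lambda^{\mot}.
\]
By compactness, this map factors through $\Sigma^{k,w}H\Lambda_j^{\mot}$ for some $j$. The obstruction to factoring it through the preceding stage lies in
\[
 \bigoplus_{|I|=j}\MGL^{k+j+2d(I),\,w+d(I)}(V).
\]
By (M1), this group vanishes when $k+j>2w$, that is, when $j>s$. The map therefore factors through the $s$-th stage. Taking realizations and pulling back by $g$ gives $\alpha|_{S_0}\in F_s$, and so $\alpha\in F_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
A Stein manifold of finite type and dimension $n$ has the homotopy type of a finite complex of dimension at most $n$. So the condition is sufficient by Theorem \ref{th:main} and Lemma \ref{lem:F}(b). Its necessity is shown in Example \ref{ex:sharp} below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (a) holds because $F_s$ is natural for continuous maps, and (d) is the case $c=1$ of Theorem \ref{th:main}.

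For (b), put $c=\lfloor(k-\log_2n)/2\rfloor$. We may assume that $c\ge1$. Then $s=k-2c\ge\log_2n$, so $\nu(s)>2^s\ge n$ and Lemma \ref{lem:F}(b) applies.

For (c), the differentials in the Atiyah--Hirzebruch spectral sequence for $\MU^*(S)$ take torsion values. Hence every integral class has a nonzero multiple in $F_0$, and $F_0$ is everything when $H^*(S;\Z)$ is torsion free.
\end{proof}

\section{Examples}

Every finite complex of dimension at most $n$, with $n\ge3$, is homotopy equivalent to an $n$-dimensional Stein manifold of finite type. Indeed, Eliashberg's theorem \cite{El} applies to a parallelizable thickening of real dimension $2n$.

Let $x_1,\ldots,x_l$ be the standard generators of $H^*((\R\mathbb P^\infty)^l;\Z/2)$. The Milnor operations are derivations with $Q_ix_j=x_j^{2^{i+1}}$. Hence
\begin{equation}\label{eq:Moore}
 Q_{l-1}\cdots Q_1Q_0(x_1\cdots x_l)=\det\bigl(x_j^{2^i}\bigr)_{1\le i,j\le l}\ne0 .
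\end{equation}

\begin{example}\label{ex:sharp}
Let $k\ge2c\ge4$, $s=k-2c$ and $n\ge k+\nu(s)$. On $(\R\mathbb P^\infty)^{s+2}\times S^{2c-3}$, let $\alpha$ be the product of the integral Bockstein of $x_1\cdots x_{s+2}$ with a generator of $H^{2c-3}(S^{2c-3};\Z)$. It has degree $k$. By \eqref{eq:Moore}, applying $Q_{s+1}\cdots Q_1$ to its mod $2$ reduction gives a nonzero class of degree $k+\nu(s)$. This class remains nonzero on the $n$-skeleton.

Let $S$ be an $n$-dimensional Stein manifold of finite type with the homotopy type of that skeleton. Lemma \ref{lem:F}(c) and Theorem \ref{th:main} show that $\alpha\notin N^cH^k(S;\Z)$.
\end{example}

With finite coefficients, the coniveau can be zero in every degree.

\begin{example}
Let $k\ge2$, and let $S$ be a Stein manifold of finite type homotopy equivalent to the $(2^{k+1}-2)$-skeleton of $(\R\mathbb P^\infty)^k$. By \eqref{eq:Moore} and Lemma \ref{lem:F}(c), the class $x_1\cdots x_k$ does not lie in $F_{k-1}$. Hence it is nonzero on the complement of every nowhere dense closed analytic subset of $S$.
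\end{example}

Finally, the supports provided by Theorem \ref{th:main} are in general transcendental.

\begin{example}
The generator of $H^n((\C^*)^n;\Z)$ is represented by a nonzero logarithmic $n$-form. By Hodge theory it is therefore nonzero on every nonempty algebraic Zariski open subset. By Corollary \ref{cor:main}(c), it nevertheless vanishes off a closed analytic subset of codimension $\lfloor n/2\rfloor$.
\end{example}

\end{document}
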